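\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathrm{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Smoothing effects for the free boundary]{Smoothing effects for the free boundary \\ of the filtration equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative solutions of $u_t=\Delta\phi(u)$ on arbitrary domains of $\R^N$, where $\phi(u)=u^m$ for small $u$ and $m>1$. The porous medium equation is the main example. We prove that the moving free boundary is the graph of a locally semiconcave function of the space variable. At each of its points, either the zero set of the solution has density one half and the free boundary is $C^\infty$, or the zero set has density zero. The points of the second kind, over all times, form a rectifiable set of dimension at most $N-1$, which is optimal. In dimensions two and three the moving free boundary is $C^\infty$ for almost every time. No flatness, monotonicity or nondegeneracy is assumed, and time need not be large.
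\end{abstract}

\keywords{Filtration equation; porous medium equation; smoothing effects; free boundary; semiconcavity; singular set; generic regularity.}

\maketitle

\section{Introduction}\label{sect: intro}

This paper deals with the \emph{smoothing of the free boundary} for nonnegative solutions of the \emph{filtration equation}
\begin{equation}\label{pb}
u_t=\Delta\phi(u) \quad \text{in } \Omega\times(0,t_*) \, ,
\end{equation}
where $\Omega$ is any domain of $\R^N$, $N\ge2$ and $t_*\in(0,\infty]$. We require that $\phi$ be $C^\infty$ in some interval $(0,\varepsilon)$ and that, for an exponent $m>1$,
\begin{gather}
\phi\in C^1([0,\infty)) \, , \quad \phi(0)=0 \, , \quad \phi'>0 \ \text{ in } (0,\infty) \, , \label{phi-1}\\
\phi_\lambda(s):=\lambda^{-m}\phi(\lambda s)\to s^m \quad \text{in } C^\infty_{\rm loc}((0,\infty)) \ \text{ as } \lambda\to0^+ . \label{phi-2}
\end{gather}
These hypotheses are in force throughout. For $C^\infty$ regularity we strengthen \eqref{phi-2} to
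\begin{equation}\label{phi-3}
\phi(s)=s^m \quad \text{for all small } s\ge0 \, .
\end{equation}
This includes the \emph{porous medium equation}, as well as nonlinearities with one power at zero and another one at infinity. The \emph{pressure} is $p:=\frac{m}{m-1}u^{m-1}$.

Fotache and Muratori \cite{FM} studied the Neumann problem for \eqref{pb} when $\phi'$ is bounded from below by two such powers and $\Omega$ supports Gagliardo-Nirenberg-Sobolev inequalities. They showed that integrable data become bounded instantly and that, if $|\Omega|<\infty$, solutions tend uniformly to their mean value. A nontrivial nonnegative solution is thus eventually positive. Before that happens it may vanish on a large set, and any smoothing beyond H\"older continuity is a question about the \emph{free boundary}, that is the boundary in $\Omega\times(0,t_*)$ of
\[
\PP:=\{u>0\}=\{(x,t):\ t>T(x)\} \, , \qquad T(x):=\inf\{t:\ u(x,t)>0\} \, .
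\]
We call $T$ the \emph{arrival time}. Singularities do occur, because fronts collide and holes close. The basic problem is to show that they are exceptional. To our knowledge, for a general solution in dimension $N\ge2$ the best available result has been the H\"older continuity of the free boundary, proved by Caffarelli and Friedman \cite{CF80} in 1980. All the smoothness theorems we know of need large times, special data or a flatness assumption.

Here we show that the moving part of the free boundary of \emph{every} solution is smooth outside a small singular set, and we identify that set with the set of critical points of $T$. The proofs rest on one inequality. In a region that is initially empty, the potential $U:=\int^t\phi(u)\,dt$ solves $U_t=\phi(\Delta U)$. Write $X=(x,t)$ and let $D=(\nabla,\partial_t)$. Near the free boundary we prove that
\begin{equation}\label{key-intro}
U(X+H)\ge U(X)+DU(X)\cdot H-C\,|H|^2\,U_t(X)
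\end{equation}
for all small $H\in\R^{N+1}$. So $U$ is convex \emph{jointly in space and time}, up to an error that vanishes on the free boundary as fast as $U_t$. Dividing by $U_t$ turns \eqref{key-intro} into a one-sided bound on the second derivatives of $T$.

\medskip

\textbf{Previous results.} A general reference for the porous medium equation is \cite{V}. In one dimension the theory is essentially complete. Interfaces are semiconvex in time \cite{CF79}, and after the waiting time they are smooth \cite{AV} and even analytic \cite{An}.

In several dimensions, Caffarelli, V\'azquez and Wolanski \cite{CVW} proved that the pressure and the free boundary of a compactly supported solution in $\R^N$ are Lipschitz once the positivity set contains a ball enclosing the initial support. In that regime, and for nondegenerate data, the free boundary is $C^{1,\alpha}$ by Caffarelli and Wolanski \cite{CW} and $C^\infty$ by Koch \cite{Ko}. Smoothness holds for a short time if the initial pressure is regular and nondegenerate \cite{DH}, and for all times if in addition its square root is concave \cite{DHL}. Kienzler, Koch and V\'azquez \cite{KKV} proved that flat solutions are smooth, and deduced large-time smoothness with no nondegeneracy assumption. We use their theorem to pass from $C^1$ to $C^\infty$. For equations with a drift, under directional monotonicity, see \cite{KZ}. On the negative side, the hole-filling solutions of Aronson and Graveleau \cite{AG} have a pressure that is not Lipschitz, and there are nonradial self-similar ways of filling a hole \cite{AA}.

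Much more is known for the obstacle problem and the one-phase Stefan problem, which serve as our model. There the alternative between regular points and points where the zero set has density zero is due to Caffarelli \cite{C77}, and it relies on the asymptotic convexity in space of the potential. The Lipschitz continuity of the melting time is in \cite{C78}. Figalli, Ros-Oton and Serra \cite{FRS24} proved that the Stefan free boundary in $\R^3$ is smooth for almost every time; see \cite{Co} for $\R^4$. Those theories exploit the fact that the potential solves a uniformly elliptic or parabolic equation with a right-hand side bounded away from zero, which is not the case here.

We borrow several ideas. The potential $U$ is the analogue of the Baiocchi-Duvaut transform, and its equation is the dual porous medium equation studied in \cite{BHV}. Comparing derivatives of a potential in order to pass from Lipschitz to $C^1$ free boundaries goes back to \cite{AC}. The passage from a dimension bound and a filling rate to generic regularity follows \cite{Mo,FRS20}, and in the borderline dimension we use a density argument familiar from Sard's theorem \cite{Ba}. The main new ingredient is \eqref{key-intro}, together with the barrier that proves it (Lemma \ref{lem: barrier}).

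\medskip

\textbf{Organization of the paper.} Section \ref{sect: res} contains the statements and a discussion of their sharpness. Section \ref{sect: basic} recalls the known facts that we use and introduces the potential. In Section \ref{sect: conv} we prove \eqref{key-intro} and the semiconcavity of $T$. Section \ref{sect: reg} treats first regular points and then singular ones.

\section{Statements of the main results}\label{sect: res}

From now on $u$ is a nonnegative, locally bounded weak solution of \eqref{pb}, in the sense of Definition \ref{def-sol}. No initial or boundary condition is imposed.

A free boundary point $(x,t)$ is called \emph{moving} if $u(\cdot,s)$ vanishes in a neighbourhood of $x$ for some $s\in(0,t)$. We let $\Gamma$ be the set of moving points and $\DD$ its projection onto $\Omega$, and we put
\[
\Gamma(t):=\{x:\ (x,t)\in\Gamma\} \, , \qquad Z(t):=\{x\in\Omega:\ u(x,t)=0\} \, .
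\]
If a free boundary point $(x,t)$ is not moving, the whole segment $\{x\}\times(0,t]$ lies in the free boundary. In other words, the interface has been waiting at $x$ since the initial time. No smoothing can take place there, see Section \ref{sec:sharp}.

Recall that $T$ is \emph{locally semiconcave} if near each point $T(x)-A|x|^2$ is concave for some $A>0$. Its superdifferential $\partial^+T(x)$ is the set of all $\zeta\in\R^N$ such that $T(y)\le T(x)+\zeta\cdot(y-x)+o(|y-x|)$ as $y\to x$.

\begin{thm}[Semiconcavity and nondegeneracy]\label{thm-semi}
The set $\DD$ is open, $\Gamma$ is the graph of $T$ over $\DD$, and $T$ is locally Lipschitz and locally semiconcave in $\DD$. Moreover, every point of $\Gamma$ has a neighbourhood in which $p(x,t)\ge c\,(t-T(x))$ for some $c>0$.
\end{thm}

We define the \emph{singular set} as the set of critical points of the arrival time:
\[
\Sigma:=\{x\in\DD:\ 0\in\partial^+T(x)\} \, .
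\]
By semiconcavity, it is relatively closed in $\DD$.

\begin{thm}[Regular and singular points]\label{thm-dich}
Let $x_0\in\DD$ and $t_0:=T(x_0)$.
\begin{itemize}
\item[(i)] If $x_0\notin\Sigma$, then $T$ is $C^1$ near $x_0$ and $\zeta:=\nabla T(x_0)\neq0$. In particular $Z(t_0)$ has density $1/2$ at $x_0$. Furthermore,
\begin{equation}\label{expansion}
p(x,t)=|\zeta|^{-2}\big(t-t_0-\zeta\cdot(x-x_0)\big)_+ + o\big(|x-x_0|+|t-t_0|\big) \, .
\end{equation}
If \eqref{phi-3} holds, then near $(x_0,t_0)$ the function $T$ is $C^\infty$ and $p|_{\PP}$ is $C^\infty$ up to the free boundary.
\item[(ii)] If $x_0\in\Sigma$, there exist $C,\sigma>0$ such that, for all small $r$, the set $Z(t_0)\cap B_r(x_0)$ lies within distance $Cr^{1+\sigma}$ of a hyperplane, and $u>0$ in $B_r(x_0)$ for $t>t_0+Cr^2$. In particular $Z(t_0)$ has density $0$ at $x_0$.
\end{itemize}
\end{thm}

\begin{thm}[Size of the singular set]\label{thm-size}
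The following properties hold.
\begin{itemize}
\item[(i)] Compact subsets of $\Sigma$ have upper Minkowski dimension at most $N-1$. Up to an $\HH^{N-1}$-null set, $\Sigma$ is covered by countably many Lipschitz hypersurfaces.
\item[(ii)] The set $T(\Sigma)$ of singular times has Hausdorff dimension at most $(N-1)/2$.
\item[(iii)] If $N\ge3$, then $\HH^{N-3}(\Sigma\cap\Gamma(t))=0$ for almost every $t$.
\end{itemize}
\end{thm}

Since $\HH^0$ is the counting measure, the last two theorems have the following immediate consequence.

\begin{cor}[Smoothness for almost every time]\label{cor-ae}
Let $N=2$ or $N=3$, and let \eqref{phi-3} hold. For almost every $t$, the set $\Gamma(t)$ is a (possibly empty) $C^\infty$ hypersurface, and the pressure is $C^\infty$ up to it with nonvanishing gradient. If $N=2$, the exceptional times form a set of Hausdorff dimension at most $1/2$.
\end{cor}

Theorem \ref{thm-semi} is proved in Section \ref{sect: conv}, and Theorems \ref{thm-dich} and \ref{thm-size} in Section \ref{sect: reg}.

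\begin{oss}[Initial and boundary value problems]\rm
The results are local, so they apply to the Cauchy problem and, inside $\Omega$, to the Dirichlet and Neumann problems. In the setting of \cite{FM} they apply to all nonnegative data in $\LL^1(\Omega)$, because the corresponding solutions are bounded for positive times \cite[Theorem 2.1]{FM}. For a bounded solution with initial datum $u_0$, finite speed of propagation shows that every free boundary point $(x,t)$ with $x\notin\operatorname{supp}u_0$ is moving. Hence $\Gamma(t)$ is the \emph{whole} free boundary as soon as $u(\cdot,t)>0$ on $\Omega\cap\operatorname{supp}u_0$. For data with no waiting time this is true for all $t>0$.
\end{oss}

\subsection{Sharpness of the results}\label{sec:sharp}

Let $\phi(u)=u^m$ and $\Omega=\R^N$. The solution with initial pressure $(|x_1|-1)_+$ has pressure $(|x_1|-1+t)_+$ until $t=1$, when its two fronts collide. Here $T(x)=1-|x_1|$ in $\DD=\{|x_1|<1\}$, and $\Sigma$ is a hyperplane. So $T$ need not be $C^1$, and the dimension $N-1$ in Theorem \ref{thm-size} cannot be lowered.

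Exceptional times cannot be avoided in Corollary \ref{cor-ae}. Indeed, when a hole closes inside $\DD$, the last points to be reached are local maxima of $T$ and thus belong to $\Sigma$. At such points the pressure may fail to be Lipschitz \cite{AG}.

The restriction to moving points is also necessary. Let $F$ be any nonempty closed set, and take $u_0^{m-1}=\min\{1,\operatorname{dist}(\cdot,F)^2\}$. Comparison with the solutions of pressure $c\,|x-y|^2/(\tau-t)$, for $y\in F$, shows that $Z(t)=F$ for small $t$. The free boundary is then $\partial F$, which can be arbitrarily rough.

We do not know whether Corollary \ref{cor-ae} holds for $N\ge4$.

\section{Weak solutions and basic properties}\label{sect: basic}

\begin{den}[Weak solutions]\label{def-sol}
A solution of \eqref{pb} is a nonnegative function $u\in\LL^\infty_{\rm loc}(\Omega\times(0,t_*))$, with $\nabla\phi(u)\in\LL^2_{\rm loc}$, that satisfies the equation in the sense of distributions.
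\end{den}

By \eqref{phi-2} we can fix $\varepsilon_0\in(0,1)$ and $C_0>1$ such that, in $(0,2\varepsilon_0]$, the function $\phi$ is smooth, \emph{convex} and smaller than $1$, with
\begin{equation}\label{phi-bounds}
C_0^{-1}s^m\le\phi(s)\le C_0\,s^m , \qquad C_0^{-1}s^{m-1}\le\phi'(s)\le C_0\,s^{m-1} .
\end{equation}
Up to changing $C_0$, these bounds hold on any bounded interval. We shall use three classical facts.
\begin{itemize}
\item \emph{H\"older continuity} \cite{DF,DGV}. Solutions are locally H\"older continuous. The interior estimate depends on $u$ and $\phi$ only through $\sup u$, $m$ and the constant in \eqref{phi-bounds} on the range of $u$.
\item \emph{Interior smoothness.} Where $0<u<2\varepsilon_0$ the solution is smooth, and the usual interior estimates for uniformly parabolic quasilinear equations apply \cite{LSU}.
\item \emph{Retention} \cite{V}. If $u(x,s)>0$, then $u(x,t)>0$ for all $t>s$. Indeed, let $(\mu,\psi)$ be the first Dirichlet eigenpair of a small ball centred at $x$. Since $\phi'(0)=0$, for small $\varepsilon$ the function $\phi^{-1}(\varepsilon e^{s-t}\psi)$ is a subsolution in that ball for $t>s$, and it stays below $u$ by comparison.
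\end{itemize}
We also need the following result, for which we refer to \cite[Theorem 1]{KKV}.

\begin{pro}[Flatness implies smoothness]\label{pro-kkv}
There exist $\delta_0,\rho_0\in(0,1)$, depending only on $N$ and $m$, with the following property. Let $u\ge0$ solve $u_t=\Delta u^m$ in $B_1\times(-1,0]$, and let the origin be a free boundary point. Suppose that, for some unit vector $n$,
\[
(n\cdot x+t-\delta_0)_+\le p(x,t)\le(n\cdot x+t+\delta_0)_+ \quad \text{in } B_1\times(-1,0] \, .
\]
Then in $B_{\rho_0}\times(-\rho_0,0]$ the free boundary is a $C^\infty$ hypersurface and $p|_{\PP}$ is $C^\infty$ up to it.
\end{pro}

We now set up the local framework used in all the proofs. Fix a point of $\Gamma$ and translate it to the origin. By retention, $u(0,t)=0$ for $t\le0$, and $u$ vanishes in a fixed neighbourhood of $x=0$ at all times before some $-\tau_0<0$. In that neighbourhood we extend $u$ by zero down to $t=-\infty$. Let
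\[
Q_\rho:=\overline{B}_\rho\times(-\infty,\rho] \, .
\]
By continuity, there exist $R,\gamma\in(0,1)$ such that $u$ is a solution near $Q_{4R}$ and, in $Q_{4R}$,
\begin{equation}\label{frame}
u\le\varepsilon_0 \, , \qquad u=0 \ \text{ for } t\le-\tau_0 \, , \qquad |u(X)-u(Y)|\le C\,|X-Y|^\gamma .
\end{equation}
The positive constants $c,C,K$ may change from line to line, and may depend on $u$ and on the chosen point. We write $f\asymp g$ for $cg\le f\le Cg$. Let
\[
v:=\phi(u) \, , \qquad a:=\phi'(u) \, , \qquad L:=\partial_t-a\,\Delta \, , \qquad U(x,t):=\int_{-\infty}^t v(x,s)\,ds \, , \qquad k:=2+\frac1{m-1} \, .
\]

\begin{pro}[The potential]\label{pro-pot}
In $Q_{3R}$ the functions $U$, $DU$ and $\nabla^2U$ are continuous and bounded, and
\begin{equation}\label{dual}
\Delta U=u \, , \qquad U_t=v=\phi(\Delta U) \, .
\end{equation}
Outside $\PP$ we have $U=0$ and $DU=0$. In $\PP\cap Q_{3R}$ the function $U$ is positive and smooth, and
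\begin{equation}\label{lin}
L(DU)=0 \, , \qquad |Dv|\le C\,u^{-K} .
\end{equation}
\end{pro}
\begin{proof}
Integrating \eqref{pb} in time gives \eqref{dual}. The regularity of $U$ then follows from \eqref{frame} and Schauder estimates. By retention, $U$ is positive exactly in $\PP$. The other points are minima of $U$, so $DU$ vanishes there. Differentiating \eqref{dual} in $\PP$ gives $L(DU)=0$.

For the last bound, let $\lambda:=u(x,t)>0$ and $\rho:=c\lambda^{\max\{1/\gamma,\,m-1\}}$. If $c$ is small, by \eqref{frame} the function $(y,s)\mapsto\lambda^{-1}u(x+\rho y,t+\lambda^{1-m}\rho^2s)$ takes values in $[1/2,2]$ on $B_1\times(-1,0]$. It solves \eqref{pb} with nonlinearity $\phi_\lambda$. By \eqref{phi-2} and interior estimates, its first derivatives at the origin are bounded uniformly in $\lambda$. Scaling back yields the claim.
\end{proof}

\begin{lem}[Comparison]\label{lem: comp}
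Let $W$ be $C^2$ in space and $C^1$ in time on a compact cylinder contained in $Q_{3R}$, with $\Delta W\ge0$. If $W_t\ge C_0(\Delta W)^m$ and $U\le W$ on the parabolic boundary, then $U\le W$ in the cylinder. If $W_t\le C_0^{-1}(\Delta W)^m$ and $U\ge W$ on the parabolic boundary, then $U\ge W$ in the cylinder.
\end{lem}
\begin{proof}
Let $s$ be the initial time and $\varepsilon>0$. At a positive maximum of $U-W-\varepsilon(t-s)$ we would have $U_t>W_t$ and $0\le\Delta U\le\Delta W$. This contradicts $U_t\le C_0(\Delta U)^m$. The second statement is proved in the same way.
\end{proof}

\begin{lem}[Finite propagation]\label{lem: finite}
Let $\overline B_\rho(y)\times[s,s+\tau]\subset Q_{3R}$. If $U(\cdot,s)=0$ in $B_\rho(y)$ and $U(y,s+\tau)>0$, then
\[
\max_{\overline B_\rho(y)}U(\cdot,s+\tau)\ge c\,\rho^{\frac{2m}{m-1}}\,\tau^{-\frac1{m-1}} .
\]
\end{lem}
\begin{proof}
For small $\kappa=\kappa(N,m,C_0)>0$, the function $W:=\kappa\,|x-y|^{\frac{2m}{m-1}}(s+2\tau-t)^{-\frac1{m-1}}$ satisfies $W_t\ge C_0(\Delta W)^m$. Suppose that the estimate fails with $c=2^{-1/(m-1)}\kappa$. As $U$ is nondecreasing in time, $U\le W$ on the parabolic boundary. Lemma \ref{lem: comp} then gives $U(y,s+\tau)=0$, a contradiction.
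\end{proof}

\section{Convexity estimates: proofs}\label{sect: conv}

The central step is to show that subsolutions of the linearized equation which are nonpositive outside $\PP$ are bounded by a multiple of $v$. Nothing is assumed about the geometry of $\PP$.

\begin{lem}\label{lem: barrier}
Let $K\ge0$. Let $z$ be continuous in $Q_{2R}$, and $C^2$ in space and $C^1$ in time in $\PP\cap Q_{2R}$. Suppose that
\[
Lz\le0 \ \text{ and } \ z\le u^{-K} \ \text{ in } \PP\cap Q_{2R} \, , \qquad z\le0 \ \text{ in } Q_{2R}\setminus\PP \, .
\]
Then $z\le Cv$ in $Q_R$, where $C$ does not depend on $z$.
\end{lem}
\begin{proof}
Let $\beta:=\frac{m-1}{2m}$ and $f(s):=2s-s^{1+\beta}$. In $(0,1]$ we have
\[
s\le f(s)\le2s \, , \qquad |f'(s)|\le2 \, , \qquad f''(s)\le-\beta s^{\beta-1} .
\]
Set
\[
\eta(x):=4R^2-|x|^2 , \qquad \ell:=\frac{4(K+m)}{m-1} \, , \qquad G:=e^t\,\eta^{-\ell}f(v) \, .
\]
Since $Lv=0$, we have $Lf(v)=-af''(v)|\nabla v|^2$. Therefore, at the points of $\PP\cap Q_{2R}$ where $\eta>0$,
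\begin{equation}\label{LG}
\frac{LG}{G}\ge1+\frac\beta2\,a\,v^\beta\,\frac{|\nabla v|^2}{v^2}-C\,\frac{a}{\eta}\,\frac{|\nabla v|}{v}-C\,\frac a{\eta^2}
\ge1-C\,\frac{a\,v^{-\beta}}{\eta^2}\ge1-C\,\frac{u^{\frac{m-1}2}}{\eta^2} \, .
\end{equation}
Here we used Young's inequality, $v\le1$ and \eqref{phi-bounds}.

Fix $\varepsilon>0$. By \eqref{frame}, the set $\{z\ge\varepsilon\}\cap Q_{2R}$ is a compact subset of $\PP$. On this set $(z-\varepsilon)/G$ is continuous, and it vanishes where $\eta=0$. Suppose that its maximum $M$ is positive, and let $X_*$ be a point where it is attained. Then $z-MG$ has a local maximum at $X_*$ relative to $Q_{2R}$, and $\eta(X_*)>0$. Hence $L(z-MG)\ge0$ at $X_*$, so that $LG\le0$ there. By \eqref{LG} we get $\eta\le Cu^{(m-1)/4}$ at $X_*$. Evaluating at this point and recalling the choice of $\ell$, we find
\[
M\le e^{\tau_0}\,\frac{\eta^\ell\,u^{-K}}{v}\le C\,u^{\frac{\ell(m-1)}4-K-m}=C \, .
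\]
In all cases, $z\le\varepsilon+CG\le\varepsilon+Cv$ in $Q_R$. It remains to let $\varepsilon\to0$.
\end{proof}

\begin{pro}[Space-time convexity]\label{pro-key}
There exists $\Lambda\ge1$ such that, for all $X\in Q_R$ and all $H\in\R^{N+1}$ with $|H|\le R$,
\begin{gather}
|\nabla U(X)|\le\Lambda\,U_t(X) \, , \label{grad}\\
U(X+H)\ge U(X)+DU(X)\cdot H-\Lambda\,|H|^2\,U_t(X) \, . \label{key}
\end{gather}
\end{pro}
\begin{proof}
By Proposition \ref{pro-pot}, Lemma \ref{lem: barrier} applies to a fixed multiple of $\pm\partial_{x_i}U$. This gives \eqref{grad}.

Next, fix $H\neq0$ and let
\[
z(X):=U(X)+DU(X)\cdot H-U(X+H) \, , \qquad X\in Q_{2R} \, .
\]
Outside $\PP$ we have $z=-U(X+H)\le0$. In $\PP$, writing $u_H:=u(\cdot+H)$ and using \eqref{dual}--\eqref{lin}, we obtain
\[
Lz=\phi(u)+\phi'(u)\,(u_H-u)-\phi(u_H)\le0 \, ,
\]
because $\phi$ is convex in $[0,\varepsilon_0]$.

We claim that $z\le C|H|^2u^{-K}$ in $\PP\cap Q_{2R}$, with $C$ and $K$ independent of $H$. If $|H|\le c\,u(X)^{1/\gamma}$ with $c$ small, then $u\ge u(X)/2$ on the segment from $X$ to $X+H$. By Proposition \ref{pro-pot} we have $|D^2U|\le Cu(X)^{-K}$ on that segment, and the claim follows from Taylor's formula. Otherwise, $z\le C\le C|H|^2u(X)^{-2/\gamma}$.

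We can therefore apply Lemma \ref{lem: barrier} to $z/(C|H|^2)$, which gives \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-semi}]
By \eqref{grad},
\begin{equation}\label{cone}
U \text{ is nondecreasing in } Q_R \text{ along every direction } (h,\tau) \text{ with } \tau\ge\Lambda|h| \, .
\end{equation}
The origin is a zero of $U$ and a limit of points of $\PP$. Hence, in $Q_R$, we have $U=0$ for $t\le-\Lambda|x|$ and $U>0$ for $t>\Lambda|x|$. So $|T(x)|\le\Lambda|x|$ in $B_{R_1}$, where $R_1:=R/(5\Lambda)$. By \eqref{cone} again, $T$ is $\Lambda$-Lipschitz in $B_{R_1}$. Thus the free boundary over $B_{R_1}$ is the graph of $T$, and all its points are moving. Since the origin was an arbitrary point of $\Gamma$, the set $\DD$ is open and $\Gamma$ is the graph of $T$ over it.

For $X=(x,t)\in\PP\cap Q_R$, let $\zeta(X):=-\nabla U(X)/U_t(X)$, so that $|\zeta(X)|\le\Lambda$. Let $x,y\in B_{R_1}$ and let $t$ be close to $T(x)$. We use \eqref{key} with $X+H=(y,T(y))$, where $U$ vanishes, and divide by $U_t(X)$:
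\[
T(y)\le t+\zeta(X)\cdot(y-x)+\Lambda\big(|y-x|^2+|T(y)-t|^2\big) \, .
\]
Set $A:=\Lambda(1+\Lambda^2)$. If $\zeta$ is any limit point of $\zeta(X)$ as $X\to(x,T(x))$ within $\PP$, it follows that
\begin{equation}\label{semi}
T(y)\le T(x)+\zeta\cdot(y-x)+A\,|y-x|^2 \quad \forall y\in B_{R_1} \, .
\end{equation}
Hence $T-A|\cdot|^2$ has a supporting affine function from above at each point of $B_{R_1}$, and so it is concave. In particular \eqref{semi} holds for every $\zeta\in\partial^+T(x)$. We record for later use that
\begin{equation}\label{limits}
\text{every limit point of } \zeta(X), \text{ as } X\to0 \text{ within } \PP, \text{ belongs to } \partial^+T(0) \, .
\end{equation}

Finally, let $X=(x,t)\in\PP$ be close to the origin, and put $d:=t-T(x)$. We apply Lemma \ref{lem: finite} in the ball of centre $x$ and radius $d/(2\Lambda)$, with $s=T(x)-d/2$ and $\tau=d$. It gives a point $y$ such that $|y-x|\le d/(2\Lambda)$ and $U(y,t-d/2)\ge cd^k$. Thanks to \eqref{cone}, the same bound holds for $U(X)$. On the other hand, \eqref{key} with $H=(0,-d)$ reads $U(X)\le d(1+\Lambda d)\,U_t(X)$. Therefore
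\begin{equation}\label{lower}
U(X)\ge c\,d^k , \qquad v(X)\ge c\,d^{k-1} .
\end{equation}
As $k-1=\frac m{m-1}$, the second bound means that $p\ge cd$.
\end{proof}

\section{Regularity of the free boundary: proofs}\label{sect: reg}

We keep the same local framework, and we use some standard properties of semiconcave functions \cite[Chapter 3]{CS}. The set $\partial^+T(0)$ is nonempty, compact and convex, and
\begin{equation}\label{Tinf}
\frac{T(rx)}r\to T_\infty(x):=\min_{\zeta\in\partial^+T(0)}\zeta\cdot x \quad \text{locally uniformly as } r\to0^+ .
\end{equation}
Moreover, if $\partial^+T$ is a singleton at every point of an open set, then $T$ is $C^1$ in that set.

\subsection{The case $\boldsymbol{0\notin\partial^+T}$: proof of Theorem \ref{thm-dich}(i)}

Suppose that $0\notin\partial^+T(0)$. Then there exist a unit vector $e$ and $\delta\in(0,1)$ such that $\zeta\cdot e\le-2\delta$ for all $\zeta\in\partial^+T(0)$. By \eqref{limits},
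\begin{equation}\label{mono}
\partial_eU\ge\delta\,U_t \quad \text{in a neighbourhood of the origin.}
\end{equation}
This bounds the speed of the front from above. We first turn it into a bound on the pressure.

\begin{lem}\label{lem: two-sided}
Let $d:=(t-T(x))_+$. In a neighbourhood of the origin, $U\asymp d^k$ and $u\asymp d^{1/(m-1)}$.
\end{lem}
\begin{proof}
The lower bounds are \eqref{lower}. Let $X=(x,t)\in\PP$ be close to the origin, write $U(X)=Md^k$, and set
\[
\widetilde U(y,s):=d^{-k}\,U(x+dy,\,t+d+ds) \, .
\]
Since $(k-2)m=k-1$, this scaling preserves the inequalities $C_0^{-1}(\Delta U)^m\le U_t\le C_0(\Delta U)^m$. So Lemma \ref{lem: comp} holds for $\widetilde U$ as well. By \eqref{cone},
\[
\widetilde U\ge M \quad \text{in } \overline B_{1/\Lambda}\times[0,1] \, .
\]
By \eqref{mono}, $U$ is nonincreasing in the direction $(-e,\delta)$. Starting from $(x,T(x))$, we deduce that
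\begin{equation}\label{still-empty}
\widetilde U(-3e/\delta,1)=0 \, .
\end{equation}
For $1/\Lambda\le|y|\le4/\delta$ and $0\le s\le1$, consider
\[
W:=\kappa\,g_+^k \, , \qquad g(y,s):=|y|^{-N}-(\delta/4)^{N}-\Lambda^N(1-s) \, .
\]
Here $\Delta g>0$ and $|\nabla g|\ge c$. Hence $\Delta W\ge c\kappa\,g_+^{k-2}$, while $W_s\le C\kappa\,g_+^{k-1}$. As $m>1$, we can fix $\kappa$, independent of $X$, so large that $W_s\le C_0^{-1}(\Delta W)^m$. The function $W$ vanishes for $s=0$ and for $|y|=4/\delta$, and $W\le\kappa\Lambda^{Nk}$. If $M\ge\kappa\Lambda^{Nk}$, then Lemma \ref{lem: comp} gives $\widetilde U\ge W$, which contradicts \eqref{still-empty}. Hence $U\le Cd^k$.

Lastly, \eqref{key} with $H=(0,d)$ gives $d(1-\Lambda d)\,v(X)\le U(x,t+d)\le Cd^k$. This is the upper bound on $u$.
\end{proof}

We now blow up at the origin. Let
\[
U_r(X):=r^{-k}\,U(rX) \, , \qquad u_r(X):=r^{-\frac1{m-1}}\,u(rX) \, .
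\]
The function $u_r$ solves \eqref{pb} with nonlinearity $\phi_\lambda$, where $\lambda=r^{1/(m-1)}$. By Lemma \ref{lem: two-sided} the $u_r$ are locally uniformly bounded, hence locally equi-H\"older. By \eqref{grad} the $U_r$ are locally equi-Lipschitz. So every sequence $r\to0$ has a subsequence along which $u_r\to\bar u$ and $U_r\to\bar U$ locally uniformly. Put
\[
\bar v:=\bar u^m , \qquad \bar a:=m\bar u^{m-1} , \qquad \bar L:=\partial_t-\bar a\Delta \, , \qquad \bar d:=(t-T_\infty(x))_+ \, .
\]
Passing to the limit, we obtain in the whole of $\R^{N+1}$
\begin{equation}\label{blow}
\Delta\bar U=\bar u \, , \qquad \bar U_t=\bar v \, , \qquad |\nabla\bar U|\le\Lambda\bar v \, , \qquad \bar U\asymp\bar d^{\,k} , \qquad \bar v\asymp\bar d^{\,k-1} , \qquad \bar a\asymp\bar d \, .
\end{equation}
The function $\bar U$ is $C^1$. It is also \emph{convex}, since $U_r$ satisfies \eqref{key} with $\Lambda r$ in place of $\Lambda$. Its zero set is the convex cone $\mathcal Z:=\{t\le T_\infty(x)\}$. In $\bar\PP:=\R^{N+1}\setminus\mathcal Z$ it is smooth, and
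\begin{equation}\label{blow-2}
\bar L(D\bar U)=0 \, , \qquad \bar L\bar U=-(m-1)\,\bar v \, , \qquad \bar a\,|\nabla\bar v|\le C\,\bar v \, .
\end{equation}
To see the last inequality, rescale as above a space-time ball of radius $c\,\bar d(X)$ centred at $X\in\bar\PP$. By \eqref{blow} the equation becomes uniformly parabolic, so interior estimates give $|\nabla\bar v|\le C\bar v/\bar d$.

\begin{lem}[Blow-ups are planar fronts]\label{lem: planar}
The set $\partial^+T(0)$ consists of a single vector $\zeta\neq0$, and $\frac m{m-1}\bar u^{m-1}=|\zeta|^{-2}(t-\zeta\cdot x)_+$.
\end{lem}
\begin{proof}
Fix $Y\in\partial\mathcal Z$. The convex function $\bar U$ vanishes on the ray generated by $Y$, so it is nonincreasing in the direction $Y$ everywhere. Thus
\[
z:=-Y\cdot D\bar U\ge0 \, , \qquad \bar Lz=0 \ \text{ in } \bar\PP \, , \qquad z=0 \ \text{ in } \mathcal Z \, .
\]
We show in two steps that $z\equiv0$.

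\emph{Step 1: $z$ vanishes at some point of $\bar\PP$.} Suppose instead that $z>0$ in $\bar\PP$. In the open set $\mathcal O:=\bar\PP\cap\{|X|<1\}$ consider
\[
w:=\psi\,\bar v+K\bar U \, , \qquad \psi(X):=1-2|X|^2 .
\]
By \eqref{blow-2}, for $K$ large we have
\[
\bar Lw=\bar v\,\bar L\psi-2\bar a\,\nabla\psi\cdot\nabla\bar v-K(m-1)\,\bar v\le0 \quad \text{in } \mathcal O \, .
\]
On $\mathcal Z$ both $w$ and $z$ vanish. On the unit sphere, $w=K\bar U-\bar v\le(CK\bar d-1)\,\bar v$. So the part of the sphere where $w>0$ lies in a compact subset of $\bar\PP$, on which $z$ has a positive minimum. Hence $z\ge2\varepsilon w$ on $\partial\mathcal O$ for some $\varepsilon>0$, and by the maximum principle the same holds in $\mathcal O$.

In particular $z\ge\varepsilon\bar U_t$ for $|X|\le1/2$. This says that, near the origin, $\bar U$ is nonincreasing in the direction $Y+(0,\varepsilon)$. Since $\bar U(0)=0$, that vector belongs to the cone $\mathcal Z$. This is impossible, because $Y$ lies on the graph of $T_\infty$.

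\emph{Step 2: $z\equiv0$.} Let $z(X_1)=0$ with $X_1=(x_1,t_1)\in\bar\PP$, and let $X_2\in\bar\PP\cap\{t\le t_1\}$. We have $T_\infty(x+se)\le T_\infty(x)-\delta s$ for all $s\ge0$. So, for $s$ large, the polygonal path with vertices
\[
X_1 \, , \quad X_1+(se,0) \, , \quad X_2+(se,0) \, , \quad X_2
\]
lies in $\bar\PP$, and time does not increase along it. The strong maximum principle gives $z(X_2)=0$. Thus $z=0$ for $t\le t_1$.

On any strip $t_1\le t\le t_2$, by \eqref{blow} we have $\bar a\le C(1+|x|)$ and $z\le C(1+|x|)^{k-1}$. For $K$ large, $\Psi:=e^{Kt}(1+|x|^2)^k$ satisfies $\bar L\Psi\ge0$ there, and $z/\Psi\to0$ as $|x|\to\infty$. By the maximum principle, $z\le\varepsilon\Psi$ in the strip for every $\varepsilon>0$. Hence $z\equiv0$.

\emph{Conclusion.} We have shown that $\bar U$ is constant on all lines parallel to any $Y\in\partial\mathcal Z$. In particular $\partial\mathcal Z$ is symmetric about the origin, that is, $T_\infty$ is odd. By \eqref{Tinf}, $\partial^+T(0)$ is then a single vector $\zeta$, which is not zero by assumption. So $\partial\mathcal Z$ is the hyperplane $\{t=\zeta\cdot x\}$, and $\bar U$ depends only on $t-\zeta\cdot x$. Write $\bar u=g(t-\zeta\cdot x)$. From \eqref{blow} we get $|\zeta|^2(g^m)'=g$, with $g(0)=0$ and $g>0$ in $(0,\infty)$. Integrating this equation gives the formula.
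\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dich}(i)]
Lemma \ref{lem: planar} applies at every point of the open set $\DD\setminus\Sigma$. Hence $T$ is $C^1$ there, with nonzero gradient. The limit $\bar u$ does not depend on the subsequence, which proves \eqref{expansion}.

Now assume \eqref{phi-3}. On any fixed bounded set, $u_r$ solves the porous medium equation for small $r$. Let $p_r$ be its pressure, and let $n:=-\zeta/|\zeta|$. The function $\widetilde p_r(x,t):=|\zeta|\,p_r(x,|\zeta|t)$ is again the pressure of a solution. It converges locally uniformly to $(n\cdot x+t)_+$, and by \eqref{Tinf} its arrival time converges locally uniformly to $-n\cdot x$. Consequently, for every $\varepsilon>0$ and all small $r$,
\[
(n\cdot x+t-\varepsilon)_+\le\widetilde p_r(x,t)\le(n\cdot x+t+\varepsilon)_+ \quad \text{in } B_2\times(-2,2) \, .
\]
Consider the free boundary point of $\widetilde p_r$ lying over $x=-\rho_0n/2$. Its time tends to $\rho_0/2$ as $r\to0$. For small $r$ we can apply Proposition \ref{pro-kkv} at that point, and the cylinder in which it gives smoothness contains a full neighbourhood of the origin. So near the origin $p|_\PP$ is $C^\infty$ up to the free boundary. The latter is a $C^\infty$ hypersurface and the graph of the $C^1$ function $T$, whence $T$ is $C^\infty$.
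\end{proof}

\subsection{The case $\boldsymbol{0\in\partial^+T}$: proof of Theorems \ref{thm-dich}(ii) and \ref{thm-size}}

Taking $\zeta=0$ in \eqref{semi}, we have
\begin{equation}\label{clean}
T(y)\le T(x)+A\,|y-x|^2 \quad \forall x\in\Sigma\cap B_{R_1} \, , \ \forall y\in B_{R_1} \, ,
\end{equation}
and therefore
\begin{equation}\label{quad}
|T(x)-T(y)|\le A\,|x-y|^2 \quad \forall x,y\in\Sigma\cap B_{R_1} \, .
\end{equation}
Thus the ball of radius $r$ around a singular point is filled within a time of order $r^2$. As the pressure is small there, this can only happen if the empty region is thin.

\begin{lem}\label{lem: thin}
Let $\sigma:=\gamma(m-1)/2$. There exist $r_0\in(0,R_1/4)$ and $C>0$ such that, for all $x\in\Sigma\cap\overline B_{r_0}$ and $r\le r_0$, the set
\[
E:=\{y\in B_r(x):\ T(y)\ge T(x)-Ar^2\}
\]
lies within distance $Cr^{1+\sigma}$ of a hyperplane $\Pi_{x,r}$ through $x$.
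\end{lem}
\begin{proof}
The concave function $T-A|\cdot-x|^2$ is at least $s:=T(x)-2Ar^2$ on $E$. Hence $T\ge s$ on the convex hull of $E$. Suppose that this hull contains a ball $B_\rho(y)$, and let $\tau:=4Ar^2$. Then $U(\cdot,s)=0$ in $B_\rho(y)$, while $U(y,s+\tau)>0$ by \eqref{clean}.

Since $u(x,T(x))=0$, by \eqref{frame} we have $u\le Cr^\gamma$ in $\overline B_\rho(y)\times[s,s+\tau]$. So $U\le C\tau r^{\gamma m}$ in this cylinder, and Lemma \ref{lem: finite} yields
\[
c\,\rho^{\frac{2m}{m-1}}\,\tau^{-\frac1{m-1}}\le C\,\tau\,r^{\gamma m} , \qquad \text{that is} \qquad \rho\le C\,r^{1+\sigma} .
\]
By John's lemma, the width of a bounded convex set is at most a dimensional constant times its inradius. Since $x\in E$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dich}(ii)]
The set $E$ contains $Z(T(x))\cap B_r(x)$. So it is enough to apply Lemma \ref{lem: thin} and \eqref{clean} at $x=0$.
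\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-size}]
By a covering argument we may replace $\Sigma$ with the compact set $S:=\Sigma\cap\overline B_{r_0}$. By \eqref{quad} and Lemma \ref{lem: thin},
\begin{equation}\label{strip}
S\cap B_r(x)\subset\{y:\ \operatorname{dist}(y,\Pi_{x,r})\le Cr^{1+\sigma}\} \quad \forall x\in S \, , \ \forall r\le r_0 \, .
\end{equation}

\emph{Step 1: dimension.} Let $\mathcal N(r)$ be the least number of balls of radius $r$, centred on $S$, that cover $S$. From \eqref{strip} we get $\mathcal N(r^{1+\sigma})\le Cr^{-\sigma(N-1)}\mathcal N(r)$. So $r^{N-1}\mathcal N(r)$ grows at most by a fixed factor when $r$ is replaced by $r^{1+\sigma}$. Any small $r$ is reached from the interval $[r_0^{1+\sigma},r_0]$ in $O(\log|\log r|)$ such steps. Hence, for small $r$,
\begin{equation}\label{count}
\mathcal N(r)\le C\,r^{1-N}\,|\log r|^{K} .
\end{equation}
This is the Minkowski bound in (i). By \eqref{quad}, $T(S)$ is covered by $\mathcal N(r)$ intervals of length $2Ar^2$, which proves (ii).

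\emph{Step 2: rectifiability.} For $j$ large, let $\rho_j:=2^{-j}$. Let $S_j$ be the set of all $x\in S$ such that $S\cap B_{\rho_j}(x)$ lies within distance $\rho_j^{1+\sigma/2}$ of some affine subspace of dimension $N-2$. By \eqref{count}, $S_j$ is covered by $Cj^K\rho_j^{1-N}$ balls of radius $\rho_j$ centred on $S_j$. The part of $S$ in each of them is covered by $C\rho_j^{-\sigma(N-2)/2}$ balls of radius $\rho_j^{1+\sigma/2}$. The $(N-1)$-th powers of all these radii add up to at most $Cj^K\rho_j^{\sigma/2}$, which is summable in $j$. Hence the set $S'$ of points belonging to infinitely many $S_j$ is $\HH^{N-1}$-null.

Now let $x\in S\setminus S'$, and let $\theta_j\in[0,\pi/2]$ be the angle between $\Pi_{x,\rho_j}$ and $\Pi_{x,\rho_{j-1}}$. If $\theta_j>0$, then by \eqref{strip} the set $S\cap B_{\rho_j}(x)$ lies within distance $C\rho_j^{1+\sigma}/\theta_j$ of the intersection of these two hyperplanes. For large $j$ we have $x\notin S_j$, and so $\theta_j\le C\rho_j^{\sigma/2}$. Therefore the hyperplanes converge to some $\Pi_x$, and
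\[
\operatorname{dist}(y,\Pi_x)=o(|y-x|) \quad \text{as } y\to x \text{ in } S \, .
\]
By the standard cone criterion \cite[Lemma 15.13]{Ma}, the points with this property are covered by countably many Lipschitz graphs. This completes the proof of (i).

\emph{Step 3: time slices.} Let $N\ge3$, and denote by $\HH^{N-3}_\infty$ the Hausdorff content, which has the same null sets as $\HH^{N-3}$. If $F$ is covered by countably many sets $F_i\subset S$, then
\begin{equation}\label{slice}
\int^*\HH^{N-3}_\infty\big(F\cap\{T=t\}\big)\,dt\le C\sum_i(\operatorname{diam}F_i)^{N-3}\,\operatorname*{osc}_{F_i}T \, ,
\end{equation}
where $\int^*$ is the upper integral. By \eqref{quad}, the right-hand side is at most $C\sum_i(\operatorname{diam}F_i)^{N-1}$. So the left-hand side vanishes whenever $\HH^{N-1}(F)=0$.

In view of Step 2, it remains to consider the intersection of $S$ with one Lipschitz graph. We identify it, in a bi-Lipschitz way, with a compact set $F\subset\R^{N-1}$ on which $|T(y)-T(y')|\le C|y-y'|^2$. By the above, we only have to deal with the set $F^1$ of Lebesgue density points of $F$.

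Fix $y\in F^1$ and an integer $n\ge1$. Given $y'\in F$, divide the segment $[y,y']$ into $n$ equal parts. If $y'$ is close enough to $y$, each point of the subdivision is within distance $|y-y'|/n$ of $F$. So $y$ and $y'$ are joined by a chain in $F$ made of $n$ steps, each of length at most $3|y-y'|/n$. This gives $|T(y)-T(y')|\le C|y-y'|^2/n$. As $n$ is arbitrary, for every $\varepsilon>0$ there exists $r_y\in(0,1)$ such that
\[
\operatorname*{osc}_{F\cap B_{5r_y}(y)}T\le\varepsilon\,r_y^2 \, .
\]
By Vitali's lemma, we can select disjoint balls $B_{r_{y_i}}(y_i)$ whose fivefold enlargements cover $F^1$. They lie in a fixed bounded subset of $\R^{N-1}$, so $\sum_ir_{y_i}^{N-1}\le C$. For this covering of $F^1$, the right-hand side of \eqref{slice} is at most $C\varepsilon$. Letting $\varepsilon\to0$ proves (iii).
\end{proof}

\end{document}
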